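\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\dxdt}{\,dx\,dt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[One entropy and unbounded solutions]
{Nonuniqueness and compactness estimates for unbounded solutions
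of Burgers' equation with one entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For Burgers' equation, the local energy inequality is known to single out
the entropy solution among weak solutions in $L^4_{\loc}$. The inequality
itself makes sense in $L^3_{\loc}$. We show that it does not imply uniqueness
in this class. Every bounded initial function that produces a shock has
infinitely many weak solutions that obey the energy inequality and belong
to $L^p_{\loc}$ for all $p<2+\sqrt3$. We also show that the exponent $4$ is not
optimal: uniqueness, together with a quantitative compactness estimate,
holds in $L^{23/6}_{\loc}$. The proof of this second result rests on a nonlinear
interaction identity, applied at all scales.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We study weak solutions of the Cauchy problem for Burgers' equation,
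\begin{equation}\label{burgers}
	u_t+\bigl(u^2/2\bigr)_x=0,\qquad u(x,0)=u_0(x),
\end{equation}
where $(x,t)\in\R\times\R_+$ and $u_0$ is bounded. The solutions are
required to satisfy just one entropy condition, the local energy inequality
\begin{equation}\label{energy}
	\bigl(u^2/2\bigr)_t+\bigl(u^3/3\bigr)_x\le0.
\end{equation}
They are not assumed to be bounded. Both \eqref{burgers} and \eqref{energy}
are meaningful as soon as $u\in L^3_{\loc}$; see Section \ref{sec:main} for the
precise definitions.

The classical uniqueness theory \cite{Kruzkov} uses all convex entropies.
Many approximations of \eqref{burgers}, such as those with hyperviscosity or
dispersion, have an energy balance but no maximum principle and no
obvious further entropies. It is therefore useful to know when \eqref{energy}
alone is enough. Panov \cite{Panov} proved that it is enough for bounded
solutions, and Krupa and Vasseur \cite{KV} gave a relative entropy proof under
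a trace assumption. De Lellis, Otto, and Westdickenberg \cite{DOW} replaced
boundedness by $u\in L^4_{\loc}$, and their theorem has been applied to the
Kuramoto--Sivashinsky equation \cite{GO}. Cao and Chen \cite{CC} extended
it to general convex fluxes and entropies, under growth conditions for
unbounded solutions. To our knowledge, the exponent $4$ for
\eqref{burgers}, \eqref{energy} has not been lowered, and no counterexample
has been given for a smaller exponent. This leaves two questions. Does
\eqref{energy} imply uniqueness in its natural class $L^3_{\loc}$? If not, is
$L^4_{\loc}$ the right class?

We show that the answer to both is no. Let $p_c$ be the infimum of the
exponents $p\ge3$ such that \eqref{burgers}, \eqref{energy} has only one solution
in $L^p_{\loc}$ for every bounded $u_0$. Our results give
\begin{equation}\label{range}
	3.732\ldots=2+\sqrt3\ \le\ p_c\ \le\ \frac{23}{6}=3.833\ldots
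\end{equation}
We do not determine the exact value of $p_c$.

The starting point is the approach to quantitative compactness of Karlsen and
Towers \cite{KT}, which needs one entropy and one interaction identity.
It builds on the work of Golse and Perthame \cite{GP} and on
compensated compactness \cite{Tartar}; see also \cite{GJO,LO}. To recall it,
let $A,B,D,E$ be the increments of $u$, $u^2/2$, $u^2/2$, $u^3/3$ under a
spatial shift $h$. The time derivative of the interaction functional
$\iint_{x<y}A(x)D(y)\,dx\,dy$ is, up to entropy production terms, the
integral of
\begin{equation}\label{quartic}
	AE-DB=\frac1{12}\abs{u(x+h,t)-u(x,t)}^4 .
\end{equation}
This yields a translation estimate. It also explains the exponent $4$:
for less integrable solutions the quantity \eqref{quartic} need not be
integrable, and the identity cannot be justified.

To go below $L^4$ we make the functional nonlinear. Let $a$ and $\sigma$ be
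the mean and the variance of $u$ with respect to the heat kernel in $x$ at
time $s$. We replace the bilinear functional by
\begin{equation}\label{functional}
	\int a_x\,\sigma^{(p-2)/2}\,dx .
\end{equation}
Its time derivative contains a determinant like $AE-DB$, now with the weight
$\sigma^{(p-4)/2}$, which is small where $u$ oscillates strongly. The weighted
determinant has no sign. However, for $p=23/6$ it bounds the growth in $s$
of an explicit function $\mB\ge\sigma^{p/2}$ of the first three local
moments of $u$. Since $\mB$ tends to zero as $s\to0$ when $u\in L^p_{\loc}$,
we obtain a bound for $\sigma$, and hence for the translates of $u$.
The use of a Bellman function along the heat flow is borrowed from harmonic
analysis \cite{Burkholder,PV}. The conclusion is analogous to the
regularity of very weak solutions of elliptic problems \cite{IS}.

The counterexamples come from the directions in which the determinant
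vanishes. We use convex integration \cite{MS}, viewing the equation and its
entropy as a differential inclusion as in \cite{KMS}. The mechanism is a
staircase laminate, a device introduced by Faraco \cite{Faraco} and used to
construct very weak solutions of elliptic equations in \cite{AFS,CT}.
The construction starts from a wedge-shaped subsolution, as in
\cite{Sz,CDK}. What is new here is the particular staircase, which gives
the exponent $2+\sqrt3$, and the pairing of \eqref{functional} with the
function $\mB$.

\medskip

The paper is organized as follows. Section \ref{sec:main} contains the
definitions and the main results. Section \ref{sec:prelim} collects the
algebraic facts about moments. In Section \ref{sec:translates} we prove the
interaction identity, the translation estimate, and the uniqueness result.
In Section \ref{sec:construction} we construct the counterexamples.

\section{Admissible solutions and main results}\label{sec:main}

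Throughout, $u_0\in L^\infty(\R)$, and $\bar u$ denotes the entropy solution
of \eqref{burgers}. We call $u\in L^3_{\loc}(\R\times[0,\infty))$ an
\textit{admissible solution} if
\begin{align}
	\label{weak}
	&\iint\Bigl(u\,\phi_t+\frac{u^2}{2}\phi_x\Bigr)\dxdt
	+\int u_0\,\phi(x,0)\,dx=0,\\
	\label{weak-energy}
	&\iint\Bigl(\frac{u^2}{2}\phi_t+\frac{u^3}{3}\phi_x\Bigr)\dxdt
	+\int \frac{u_0^2}{2}\,\phi(x,0)\,dx\ge0
\end{align}
for all nonnegative $\phi\in C_c^\infty(\R\times[0,\infty))$.

We use the following standard facts \cite{Dafermos}. The function $\bar u$ is
bounded and lies in $BV_{\loc}(\R\times(0,\infty))$, and
$\bar u(\cdot,t)\in BV_{\loc}(\R)$ for $t>0$. Moreover $\bar u=\bar v_x$ and
$\bar u^2=-2\bar v_t$, where $\bar v$ is given by the Hopf--Lax formula
\begin{equation}\label{HL}
	\bar v(x,t)=\min_{y}\Bigl(v_0(y)+\frac{(x-y)^2}{2t}\Bigr),
	\qquad v_0'=u_0 .
\end{equation}
We say that $\bar u$ has a \textit{shock} at $(x_0,t_0)$, $t_0>0$, if
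$\bar u(x_0-,t_0)>\bar u(x_0+,t_0)$. For example, every nonzero
$u_0\in C_c^\infty(\R)$ produces a shock. Set
\[
	p_*:=2+\sqrt3 .
\]

Our first main result is the following.

\begin{theorem}\label{thm:nonunique}
\textup{(i)} Suppose that $\bar u$ has a shock at $(x_0,t_0)$. Then there are
infinitely many admissible solutions that belong to
$L^p_{\loc}(\R\times[0,\infty))$ for all $p<p_*$. They agree with $\bar u$ for
$t<t_0$, and they are bounded outside any prescribed neighborhood of $(x_0,t_0)$.

\textup{(ii)} Suppose that $u_0=u_-$ for $x<0$ and $u_0=u_+$ for $x>0$, where
$u_->u_+$ are constants. Then there are infinitely many admissible solutions,
in $L^p_{\loc}(\R\times[0,\infty))$ for all $p<p_*$, for which
\eqref{weak-energy} is an equality.

\textup{(iii)} On every nonempty bounded open set $O\subset\R^2$ there is a
sequence $u_n$ of weak solutions of Burgers' equation, satisfying \eqref{energy}
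with equality and bounded in $L^p(O)$ for each $p<p_*$, such that $u_n\to0$ and
$u_n^2\to1$ in the sense of distributions.
\end{theorem}

Part (iii) shows that one entropy gives no compactness in $L^p$ for $p<p_*$.
The second main result goes in the opposite direction, and it allows
entropy production of either sign.

\begin{theorem}\label{thm:estimate}
Let $O\subset\R^2$ be open, and suppose that $u\in L^{23/6}_{\loc}(O)$ satisfies
\begin{equation}\label{local-system}
	u_t+\bigl(u^2/2\bigr)_x=0,\qquad
	\bigl(u^2/2\bigr)_t+\bigl(u^3/3\bigr)_x=\mu
\end{equation}
in the sense of distributions, where $\mu$ is a signed Radon measure.
Then $u\in L^4_{\loc}(O)$. For every compact $K\subset O$ and all
sufficiently small $h>0$,
\begin{equation}\label{translates}
	\iint_K\abs{u(x+h,t)-u(x,t)}^4\dxdt\le C h^{1/2}.
\end{equation}
The constant $C$ depends only on $K$, $O$, and bounds for
$\norm{u}_{L^{23/6}}$ and $\abs{\mu}$ on a compact neighborhood of $K$.
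\end{theorem}

\begin{corollary}\label{cor:unique}
If $\mu\le0$ in Theorem \ref{thm:estimate}, then $u$ is a locally bounded
entropy solution in $O$. For every $u_0\in L^\infty(\R)$, the only admissible
solution in $L^{23/6}_{\loc}(\R\times(0,\infty))$ is $\bar u$.
\end{corollary}

The corollary uses the following theorem of De Lellis, Otto, and
Westdickenberg \cite{DOW}: \textit{if $u\in L^4_{\loc}(O)$ satisfies
\eqref{local-system} with $\mu\le0$, then $u$ is locally bounded and is an
entropy solution in $O$.}

\begin{remark}
Our arguments do not cover $2+\sqrt3\le p<23/6$. We expect that
$p_c=2+\sqrt3$, but we have no proof of this.
\end{remark}

\begin{remark}
We write $A\lesssim B$ if $A\le CB$, with $C$ independent of the
smoothing and iteration parameters.
\end{remark}

We end this section with the formulation on which both proofs are based.
For $M=(m_1,m_2,m_3)$, consider the linear system
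\begin{equation}\label{linear}
	\partial_t m_1+\tfrac12\partial_x m_2=g_1,\qquad
	\tfrac12\partial_t m_2+\tfrac13\partial_x m_3=g_2 .
\end{equation}
Then \eqref{local-system} says that $(g_1,g_2)=(0,\mu)$ and that $M$ takes
its values on the curve
\[
	P(\lambda):=(\lambda,\lambda^2,\lambda^3),\qquad\lambda\in\R .
\]
The interaction determinant is the quadratic form
\[
	\Gamma(Y):=\tfrac13Y_1Y_3-\tfrac14Y_2^2,\qquad Y\in\R^3,
\]
and \eqref{quartic} reads $\Gamma(P(\lambda)-P(\lambda'))=(\lambda-\lambda')^4/12$.
Averaging $P(u)$ preserves \eqref{linear} but moves $M$ off the curve. In
Section \ref{sec:translates} we show that, if $u\in L^{23/6}_{\loc}$, then fine
averages stay quantitatively close to the curve. In Section
\ref{sec:construction} we start from a state off the curve and push it onto the
curve by adding oscillations that are summable in $L^p$ for $p<p_*$.

\section{Preliminary results}\label{sec:prelim}

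For $X=(m_1,m_2,m_3)\in\R^3$, define
\[
	a=m_1,\qquad \sigma=m_2-m_1^2,\qquad \kappa=m_3-3m_1m_2+2m_1^3,
\]
and let $\mU:=\{X:\sigma>0\}$. On $\mU$ we set $k=\kappa/\sigma^{3/2}$.
If $X$ consists of the first three moments of a probability measure, then
$a$, $\sigma$, $\kappa$ are its mean, variance, and third central moment.
Conversely,
\begin{equation}\label{invert}
	X=(a,\ a^2+\sigma,\ a^3+3a\sigma+\kappa).
\end{equation}

There are two symmetries. The \textit{Galilean map}
\[
	X\mapsto(m_1-c,\ m_2-2cm_1+c^2,\ m_3-3cm_2+3c^2m_1-c^3)
\]
is affine, sends $P(\lambda)$ to $P(\lambda-c)$, and preserves $\sigma$ and
$\kappa$. Its linear part preserves $\Gamma$ and sends $(1,2b,3b^2)$ to
$(1,2(b-c),3(b-c)^2)$. The \textit{dilation} $X\mapsto(rm_1,r^2m_2,r^3m_3)$
multiplies $\sigma$, $\kappa$, $\Gamma$ by $r^2$, $r^3$, $r^4$, respectively.

For $X\in\mU$, let $w=w(X)$ be the real root of
\[
	w^3+3\sigma w=\kappa .
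\]
It is unique and depends smoothly on $X$. Define
\begin{equation}\label{defB}
	\mB(X):=\sigma^{(p-4)/2}\Bigl((\sigma+w^2)^2+c_0\,\sigma^2\Bigr),
	\qquad p=\frac{23}{6},\quad c_0=\frac5{736}.
\end{equation}
This choice is suggested by the identity
$(\sigma+w^2)^2=-4\min_\lambda\Gamma(X-P(\lambda))$, which we will not need.
The next lemma takes the place of the positivity of \eqref{quartic}.

\begin{lemma}[convexity inequality]\label{lem:convex}
Let $p=23/6$. For all $X\in\mU$ and $Y\in\R^3$,
\begin{equation}\label{convex}
	D^2\mB(X)[Y,Y]+\frac{13}{2}\,\sigma^{(p-4)/2}\,\Gamma(Y)\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
By the two symmetries we may take $X=(0,1,k)$. Write
$\mB=\sigma^{p/2}F(k)$, and set
\[
	\alpha=Y_1,\qquad\beta=Y_2,\qquad\xi=Y_3-3\alpha-\tfrac32k\beta .
\]
At the point $X+\eps Y$ we have $\sigma=1+\eps\beta-\eps^2\alpha^2$ and
$\kappa=k+\eps(Y_3-3\alpha)-3\eps^2\alpha\beta+O(\eps^3)$. Hence, up to
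$O(\eps^3)$,
\begin{align*}
	\sigma^{p/2}&=1+\tfrac p2\eps\beta
	+\eps^2\Bigl(-\tfrac p2\alpha^2+\tfrac{p(p-2)}8\beta^2\Bigr),\\
	\kappa\sigma^{-3/2}&=k+\eps\xi
	+\eps^2\Bigl(-3\alpha\beta-\tfrac32\beta\xi
	+\tfrac32k\alpha^2-\tfrac38k\beta^2\Bigr).
\end{align*}
It follows that
\begin{align*}
	D^2\mB[Y,Y]&=(3kF'-pF)\alpha^2+\tfrac14\bigl(p(p-2)F-3kF'\bigr)\beta^2
	+F''\xi^2-6F'\alpha\beta+(p-3)F'\beta\xi,\\
	\Gamma(Y)&=\alpha^2+\tfrac13\alpha\xi+\tfrac12k\alpha\beta-\tfrac14\beta^2 .
\end{align*}
Let $R=1+w^2\ge1$ and $f=13/2$. Since $k=w^3+3w$ and $dk/dw=3R$,
\[
	F=R^2+c_0,\qquad F'=\frac{4w}3,\qquad F''=\frac4{9R},\qquad
	3kF'=4R^2+4R-8 .
\]
The terms of $D^2\mB[Y,Y]+f\Gamma(Y)$ that contain $\xi$ satisfy
\[
	\frac{4\xi^2}{9R}+\frac\xi3\bigl(f\alpha+4(p-3)w\beta\bigr)
	\ge-\frac R{16}\bigl(f\alpha+4(p-3)w\beta\bigr)^2 .
\]
Therefore the left side of \eqref{convex} is at least
$S_1\alpha^2+S_2\alpha\beta+\frac14S_3\beta^2$, where
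\begin{align*}
	S_1&=(4-p)R^2+\Bigl(4-\frac{f^2}{16}\Bigr)R+f-8-pc_0
	=\frac{(R-1)(32R+293)}{192},\\
	S_2&=w\Bigl(\frac{f(4-p)}2R+f-8\Bigr)=\frac{w\,(13R-36)}{24},\\
	S_3&=p(p-2)(R^2+c_0)-4R^2-4R+8-f-4(p-3)^2R(R-1)\\
	&=\frac{288R^2-1408R+1783}{1152}.
\end{align*}
Clearly $S_1\ge0$, and $S_3>0$ because $1408^2<4\cdot288\cdot1783$.
It remains to check that $S_1S_3\ge S_2^2$. As $w^2=R-1$, this follows from
\begin{align*}
	&(32R+293)(288R^2-1408R+1783)-384(13R-36)^2\\
	&\qquad=9216R^3-25568R^2+3936R+24755\\
	&\qquad=576R(4R-7)^2+\bigl(6688R^2-24288R+24755\bigr)>0 .
\end{align*}
The last quadratic is positive since $24288^2<4\cdot6688\cdot24755$.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $p=23/6$, and let $\av{\cdot}$ denote integration with respect to a
probability measure on $\R$ with finite $p$-th moment and positive variance.
Then $X=\av{P(\lambda)}$ satisfies
\[
	\sigma^{p/2}\le\mB(X)\lesssim\av{\abs{\lambda-a}^p}.
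\]
\end{lemma}

\begin{proof}
The lower bound is immediate from \eqref{defB}. Since $\abs{w}^3\le\abs{\kappa}$,
\[
	\mB\lesssim\sigma^{p/2}+\abs{\kappa}^{4/3}\sigma^{(p-4)/2}.
\]
Let $m=\av{\abs{\lambda-a}^p}$. H\"older's inequality gives $\sigma\le m^{2/p}$ and
$\abs{\kappa}\le\sigma^{(p-3)/(p-2)}m^{1/(p-2)}$. Thus the last term is at most
$\sigma^{20/33-1/12}\,m^{8/11}$. The exponent of $\sigma$ is positive, so this is
at most $m$.
\end{proof}

The rest of this section prepares for Section \ref{sec:construction}. We describe
the lines that meet the curve and have a direction $Y$ of the form $(1,2b,3b^2)$,
for which $\Gamma(Y)=0$. For $\lambda\in\R$, $y\ne0$, and $0<\theta<2$, let
\begin{equation}\label{lines}
	X(\lambda,y,\theta):=P(\lambda)-\theta y\,(1,2b,3b^2),\qquad b=\lambda-y .
\end{equation}
Reducing to $\lambda=0$ by a Galilean map, we find that this point has
\begin{equation}\label{line-moments}
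	a=\lambda-\theta y,\qquad\sigma=\theta(2-\theta)y^2,\qquad
	\kappa=-\theta(3-6\theta+2\theta^2)y^3 .
\end{equation}
Thus it lies in $\mU$, and $k=\sgn(y)\,q(\theta)$, where
\[
	q(\theta)=-\frac{3-6\theta+2\theta^2}{\theta^{1/2}(2-\theta)^{3/2}},\qquad
	q'(\theta)=\frac{3}{\theta^{3/2}(2-\theta)^{5/2}} .
\]
The function $q$ is an increasing diffeomorphism of $(0,2)$ onto $\R$. It
vanishes at
\[
	\theta_*=\frac{3-\sqrt3}{2},\qquad\text{and}\qquad
	\frac{2-\theta_*}{1-\theta_*}=p_* .
\]
Consequently every $X\in\mU$ can be written in the form \eqref{lines} with
$\theta\le\theta_*$. In such a representation
$\theta=q^{-1}(-\abs{k})$ and $y^2=\sigma/(\theta(2-\theta))$. We use it to define
\[
	E_p(X):=\theta\abs{y}^p,\qquad X\in\mU,\quad 3\le p\le4 .
\]
This function is positive and continuous in $(p,X)$. It controls the distance to
the curve, since \eqref{line-moments} gives
\begin{equation}\label{distance}
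	\sigma^{p/2}+\abs{\kappa}^{p/3}\lesssim E_p(X).
\end{equation}
On each line \eqref{lines}, $E_p$ is linear in $\theta$ for $\theta\le\theta_*$.
The following lemma shows that, for $p<p_*$, it drops below this linear function
just beyond $\theta_*$.

\begin{lemma}\label{lem:drop}
For $0<\eps\le1-\theta_*$ and $\theta'=\theta_*+\eps$,
\[
	E_p\bigl(X(\lambda,y,\theta')\bigr)=\varrho_p(\eps)\,\theta'\abs{y}^p,
	\qquad
	\varrho_p(\eps)=1-\frac{2\eps}{\theta_*}\Bigl(1-\frac p{p_*}\Bigr)+O(\eps^2).
\]
Here $\varrho_p(\eps)$ does not depend on $\lambda$ or $y$, and the error term
is uniform for $p\in[3,4]$.
\end{lemma}

\begin{proof}
The point $X(\lambda,y,\theta')$ has $\abs{k}=q(\theta')$ and
$\sigma=\theta'(2-\theta')y^2$. Define $\theta''<\theta_*$ by
$q(\theta'')=-q(\theta')$, so that $\theta''=\theta_*-\eps+O(\eps^2)$.
By the definition of $E_p$, the identity holds with
\[
	\varrho_p(\eps)=\frac{\theta''}{\theta'}
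	\left(\frac{\theta'(2-\theta')}{\theta''(2-\theta'')}\right)^{p/2}.
\]
Finally,
\[
	\log\varrho_p(\eps)=-\frac{2\eps}{\theta_*}
	+p\eps\Bigl(\frac1{\theta_*}-\frac1{2-\theta_*}\Bigr)+O(\eps^2)
	=-\frac{2\eps}{\theta_*}\Bigl(1-p\,\frac{1-\theta_*}{2-\theta_*}\Bigr)+O(\eps^2).
	\qedhere
\]
\end{proof}

\section{Estimate of spatial translates}\label{sec:translates}

In this section $p=23/6$, and $u$ is as in Theorem \ref{thm:estimate}.
The goal is Proposition \ref{prop:variance}, which bounds the local variance
of $u$. Theorem \ref{thm:estimate} and Corollary \ref{cor:unique} are deduced
from it at the end of the section.

Fix $\chi,\zeta\in C_c^\infty(O)$ with values in $[0,1]$, such that $\chi=1$
near $K$ and $\zeta=1$ near $\supp\chi$. For $(x,t)\in\R^2$, define the
probability measure
\[
	\nu_{x,t}=\zeta(x,t)\,\delta_{u(x,t)}
	+\bigl(1-\zeta(x,t)\bigr)\,\tfrac12(\delta_{-1}+\delta_1).
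\]
Its moments $\bigl(\zeta u,\,1+\zeta(u^2-1),\,\zeta u^3\bigr)$ satisfy
\eqref{linear} on $\R^2$, with right sides
\[
	g_1^0=\zeta_tu+\tfrac12\zeta_x(u^2-1),\qquad
	g_2^0=\zeta\mu+\tfrac12\zeta_t(u^2-1)+\tfrac13\zeta_xu^3 .
\]
Here $g_1^0\in L^{p/2}(\R^2)$ and $g_2^0$ is a finite measure. Integrating the second
equation in $x$ shows that $t\mapsto\int\zeta(u^2-1)\,dx$ has bounded
variation and compact support. Hence
\begin{equation}\label{L2bound}
	\operatorname*{ess\,sup}_t\int\zeta u^2\,dx\lesssim1 .
\end{equation}

Let $G_s(x)=(4\pi s)^{-1/2}e^{-x^2/4s}$, and let $\omega_\tau(t)$ be a standard
mollifier. For $s,\tau\in(0,1]$, write
\[
	\av{\varphi}(x,t)=\iint G_s(x-x')\,\omega_\tau(t-t')
	\int\varphi\,d\nu_{x',t'}\,dx'\,dt',
\]
and set
\[
	M=\av{P(\lambda)},\qquad\Lambda=\av{\abs{\lambda}^p}^{1/p}.
\]
The field $M$ is smooth in $(x,t,s)$ and solves $M_s=M_{xx}$. It satisfies
\eqref{linear}, where $g_1,g_2$ are the corresponding averages of $g_1^0,g_2^0$.
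It takes values in $\mU$, because the averaged measure charges both $1$ and $-1$.
We write $a$ and $\sigma$ for $a(M)$ and $\sigma(M)$.

\begin{lemma}\label{lem:apriori}
Uniformly for $s,\tau\in(0,1]$,
\begin{gather}
	\label{int-bounds}
	\iint_{\supp\chi}\Lambda^p\dxdt+\norm{g_1}_{L^{p/2}(\R^2)}
	+\norm{g_2}_{L^1(\R^2)}\lesssim1,\\
	\label{pt-bounds}
	\sigma\le\Lambda^2,\qquad\sigma\lesssim s^{-1/2},\qquad
	\abs{a_x}\lesssim s^{-1/2}\sigma^{1/2},\qquad
	\abs{\partial_xm_2}\lesssim s^{-1/2}\sigma^{1/2}\Lambda .
\end{gather}
\end{lemma}

\begin{proof}
Convolution with a probability density does not increase $L^r$ norms or total
variation. Since $\Lambda^p$ is the average of $\zeta\abs{u}^p+1-\zeta$, this gives
\eqref{int-bounds}. The first two bounds in \eqref{pt-bounds} follow from
$\sigma\le m_2$, Jensen's inequality, and \eqref{L2bound}.

Next, $G_s'(x)=-xG_s(x)/(2s)$ has integral zero. By H\"older's inequality, for
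every $r>1$ and every constant $c$,
\[
	\abs{\partial_x\av{\varphi}}\le C_r\,s^{-1/2}\av{\abs{\varphi-c}^r}^{1/r}.
\]
At a given point, take $\varphi=\lambda$, $c=a$, $r=2$ to obtain the third bound.
For the fourth, take $\varphi=\lambda^2$, $c=a^2$, and $1/r=1/2+1/p$, and apply
H\"older's inequality to $(\lambda-a)(\lambda+a)$.
\end{proof}

The next identity is a nonlinear counterpart of the interaction identities in
\cite{GP,KT}. Its first term on the right comes from the time derivative of
\eqref{functional} and from the corresponding flux.

\begin{lemma}[weighted interaction identity]\label{lem:interaction}
Let $\Phi=\sigma^{(p-2)/2}/(p-2)$. Then
\begin{equation}\label{interaction}
	\begin{split}
	\iint\chi\,\sigma^{(p-4)/2}\,\Gamma(M_x)\dxdt
	&=\iint\Phi\,(a_x\chi_t-a_t\chi_x)\dxdt\\
	&\quad-\frac12\iint\chi\,\sigma^{(p-4)/2}g_1\,\partial_xm_2\dxdt\\
	&\quad+\iint\chi\,\sigma^{(p-4)/2}g_2\,a_x\dxdt\\
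	&=:\mathcal R_1+\mathcal R_2+\mathcal R_3 .
	\end{split}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{linear} and $m_2=a^2+\sigma$,
\begin{align*}
	\Gamma(M_x)&=a_x\bigl(g_2-\tfrac12\partial_tm_2\bigr)
	-\tfrac12\partial_xm_2\,(g_1-a_t)\\
	&=\tfrac12(a_t\sigma_x-a_x\sigma_t)-\tfrac12g_1\partial_xm_2+g_2a_x .
\end{align*}
Moreover,
\[
	\tfrac12\sigma^{(p-4)/2}(a_t\sigma_x-a_x\sigma_t)
	=a_t\Phi_x-a_x\Phi_t=(a_t\Phi)_x-(a_x\Phi)_t .
\]
Multiply by $\chi$ and integrate by parts.
\end{proof}

\begin{lemma}\label{lem:growth-s}
Let $I(s,\tau)=\iint\chi\,\mB(M)\dxdt$. Then
\[
	\partial_sI(s,\tau)\lesssim s^{-(p-1)/4},\qquad
	\lim_{(s,\tau)\to(0,0)}I(s,\tau)=0 .
\]
\end{lemma}

\begin{proof}
Since $M_s=M_{xx}$, Lemmas \ref{lem:convex} and \ref{lem:interaction} give
\begin{align*}
	\partial_sI&=\iint\chi_{xx}\,\mB(M)\dxdt-\iint\chi\,D^2\mB(M)[M_x,M_x]\dxdt\\
	&\le\iint\chi_{xx}\,\mB(M)\dxdt
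	+\frac{13}2\,(\mathcal R_1+\mathcal R_2+\mathcal R_3).
\end{align*}
By Lemma \ref{lem:growth}, $\mB(M)\lesssim\Lambda^p$, so the first integral is
$\lesssim1$.

\medskip\noindent{\bf Estimates of $\mathcal R_1$, $\mathcal R_2$.}
We use $\abs{a_t}\le\abs{g_1}+\abs{\partial_xm_2}$, the bounds \eqref{pt-bounds},
and $p>3$ to obtain
\[
	\abs{\mathcal R_1}+\abs{\mathcal R_2}\lesssim s^{-1/2}\iint_{\supp\chi}
	\Bigl(\Lambda^{p-1}+\Lambda^p+\Lambda^{p-2}\abs{g_1}\Bigr)\dxdt
	\lesssim s^{-1/2}.
\]
The last step is H\"older's inequality and \eqref{int-bounds}.

\medskip\noindent{\bf Estimate of $\mathcal R_3$.}
Again by \eqref{int-bounds} and \eqref{pt-bounds},
\[
	\abs{\mathcal R_3}\lesssim s^{-1/2}\norm{\sigma}_{L^\infty}^{(p-3)/2}
	\norm{g_2}_{L^1}\lesssim s^{-(p-1)/4}.
\]
Since $(p-1)/4>1/2$, the bound for $\partial_sI$ follows.

\medskip\noindent{\bf The limit.}
By Lemma \ref{lem:growth} and Jensen's inequality,
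\[
	I(s,\tau)\lesssim\iint\chi\av{\abs{\lambda-u(x,t)}^p}\dxdt .
\]
On $\supp\chi$ we have $u=\zeta u$. Hence the right side is at most
\[
	\iint G_s(x')\,\omega_\tau(t')
	\norm{(\zeta u)(\cdot-x',\cdot-t')-\zeta u}_{L^p}^p\,dx'\,dt'
\]
plus the contribution of the shifts $(x',t')$ that move some point of $\supp\chi$
out of $\{\zeta=1\}$. The first term tends to zero by continuity of translations
in $L^p$. The second tends to zero because these shifts stay away from the
origin, so their total weight tends to zero.
\end{proof}

From now on, $a^{(s)}$ and $\sigma^{(s)}$ denote the mean and the variance formed
with $G_s$ alone, without averaging in time. The bounds \eqref{pt-bounds} hold for
them for a.e.~$t$, with the same proof.

\begin{proposition}\label{prop:variance}
For $0<s\le1$,
\[
	\iint\chi\,\bigl(\sigma^{(s)}\bigr)^{p/2}\dxdt\lesssim s^{(5-p)/4},
	\qquad
	\iint\chi\,\bigl(\sigma^{(s)}\bigr)^{2}\dxdt\lesssim s^{1/4}.
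\]
\end{proposition}

\begin{proof}
For $0<\tau<s$, Lemmas \ref{lem:growth} and \ref{lem:growth-s} give
\[
	\iint\chi\,\sigma^{p/2}\dxdt\le I(s,\tau)\le I(\tau,\tau)+Cs^{(5-p)/4}.
\]
Let $\tau\to0$. Along a subsequence $\sigma\to\sigma^{(s)}$ a.e., and Fatou's
lemma yields the first estimate. The second follows from the first and
$\bigl(\sigma^{(s)}\bigr)^{(4-p)/2}\lesssim s^{-(4-p)/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
Let $K'$ be a compact neighborhood of $K$ on which $\chi=1$. Since
$G_{s/2}\le\sqrt2\,G_s$, we have
$\abs{a^{(s/2)}-a^{(s)}}\le\sqrt{2\sigma^{(s)}}$. By Proposition
\ref{prop:variance} and \eqref{pt-bounds},
\[
	\bigl\|a^{(s/2)}-a^{(s)}\bigr\|_{L^4(K')}\lesssim s^{1/16},\qquad
	\bigl\|\partial_xa^{(s)}\bigr\|_{L^4(K')}\lesssim s^{-1/2+1/16}.
\]
As $s\to0$, $a^{(s)}=G_s*(\zeta u)$ tends to $u$ in $L^p(K')$. Summing the first
bound over $s,s/2,s/4,\dots$ gives $\|u-a^{(s)}\|_{L^4(K')}\lesssim s^{1/16}$.
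The function $a^{(1)}$ is bounded by \eqref{L2bound}, so $u\in L^4(K')$.
Finally, with $s=h^2$ and $h$ small,
\[
	\norm{u(\cdot+h,\cdot)-u}_{L^4(K)}
	\le2\bigl\|u-a^{(s)}\bigr\|_{L^4(K')}
	+h\bigl\|\partial_xa^{(s)}\bigr\|_{L^4(K')}\lesssim h^{1/8},
\]
which is \eqref{translates}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unique}]
The first assertion follows from Theorem \ref{thm:estimate} and the theorem of
\cite{DOW} quoted in Section \ref{sec:main}. Now let $u$ be an admissible solution
in $L^{23/6}_{\loc}(\R\times(0,\infty))$. Its energy production is a nonpositive
distribution, hence a Radon measure. So $u$ is a locally bounded entropy solution
for $t>0$.

By \eqref{weak} there is a function $v$ with $v_x=u$, $v_t=-u^2/2$, and
$v(\cdot,0)=v_0$. It is locally Lipschitz for $t>0$, and continuous in $t\ge0$ with
values in $L^1_{\loc}$. By \eqref{weak-energy},
$u\in L^\infty_{\loc}([0,\infty);L^2_{\loc}(\R))$. Thus $v$ is locally uniformly
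$1/2$-H\"older continuous in $x$, and so it is continuous up to $t=0$.

Since $v_t+cv_x\le c^2/2$ a.e.\ for each $c\in\R$,
\[
	v(x,t)\le v(y,t')+\frac{(x-y)^2}{2(t-t')},\qquad0<t'<t,\quad x,y\in\R .
\]
Equality holds when $(y,t')$ lies on the minimal backward characteristic through
$(x,t)$. This characteristic is a straight line whose speed is the value of $u$
along it \cite[Chapter 11]{Dafermos}. That statement is local, and a straight
line stays in a bounded set for $0<t'<t$, so the characteristic exists for all
such $t'$. Letting $t'\to0$, we find that $v$ is given by \eqref{HL}.
Hence $u=\bar u$.
\end{proof}

\section{Construction of admissible solutions}\label{sec:construction}

In this section we prove Theorem \ref{thm:nonunique}. The main step is
Proposition \ref{prop:fill}, which replaces a constant state in $\mU$ by a
field with values on the curve. For a function $\phi(x,t)$, set
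\[
	\mD\phi:=(\phi_{xx},\,-2\phi_{xt},\,3\phi_{tt}).
\]
Every field $\mD\phi$ solves \eqref{linear} with $g_1=g_2=0$.

\begin{lemma}[one oscillation]\label{lem:step}
Let $\Omega\subset\R^2$ be bounded and open, and let $M$ be a continuous map of
$\Omega$ into a compact subset of $\mU$. Let $0<\eps\le1-\theta_*$ and $\delta>0$.
Then there is $\phi\in C_c^\infty(\Omega)$ such that
$\norm{\phi}_{C^1}\le\delta$, the field $M+\mD\phi$ takes values in a compact subset
of $\mU$, and, for all $p\in[3,4]$,
\begin{align}
	\label{step1}
	\iint_\Omega E_p(M+\mD\phi)\dxdt
	&\le\varrho_p(\eps)\iint_\Omega E_p(M)\dxdt+\delta,\\
	\label{step2}
	\iint_\Omega\abs{\phi_{xx}}^p\dxdt&\le2\iint_\Omega E_p(M)\dxdt+\delta .
\end{align}
\end{lemma}

\begin{proof}
First let $\Omega$ be the unit square centered at the origin, and let
$M=X(\lambda,y,\theta)$ be constant, with $\theta\le\theta_*$. Put $b=\lambda-y$ and
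$\theta'=\theta_*+\eps\le1$, and fix a small $\theta_0\in(0,\theta)$. Choose a
smooth $1$-periodic function $\Theta$ with values in $[\theta_0,\theta']$ and mean
$\theta$, which equals $\theta_0$ or $\theta'$ outside a small part of each period.
The fraction of a period on which $\Theta=\theta'$ is at most $\theta/\theta'$.
Let $H$ be periodic with $H''=-y(\Theta-\theta)$. Let $\eta\in C_c^\infty(\Omega)$
take values in $[0,1]$ and equal $1$ outside a set of small measure. Define
\[
	\phi=N^{-2}\,\eta(x,t)\,H\bigl(N(x-bt)\bigr).
\]
As $N\to\infty$ we have $\norm{\phi}_{C^1}\to0$ and, uniformly in $\Omega$,
\[
	M+\mD\phi=X\bigl(\lambda,y,\theta+\eta(\Theta-\theta)\bigr)+O(1/N),
\]
where $\Theta$ is evaluated at $N(x-bt)$. The leading term lies on a compact
segment in $\mU$. By Lemma \ref{lem:drop}, the integral of $E_p(M+\mD\phi)$ is at most
\[
	\frac{\theta}{\theta'}\,\varrho_p(\eps)\,\theta'\abs{y}^p+\theta_0\abs{y}^p
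	=\varrho_p(\eps)E_p(M)+\theta_0\abs{y}^p,
\]
up to an error that is made arbitrarily small by the choice of $\Theta$ and
$\eta$, and then of $N$. Since $\theta_0$ can be taken as small as we wish, this
proves \eqref{step1}. Next, $\abs{\Theta-\theta}\le1$, and the mean of
$\abs{\Theta-\theta}$ is at most $2\theta$. So the mean of $\abs{H''}^p$ is at
most $2\theta\abs{y}^p=2E_p(M)$, which gives \eqref{step2} for large $N$. All errors
are uniform for $p\in[3,4]$.

In the general case, fix $\delta'>0$. For $z\in\Omega$, let $\phi_z$ be the function
just constructed for the constant state $M(z)$ and the tolerance $\delta'$. Let
$Q\subset\Omega$ be the closed square with center $z$ and side $r$, and consider
$r^2\phi_z((\cdot-z)/r)$. By the continuity of $M$ and of $(p,X)\mapsto E_p(X)$,
for all small $r$ this function has $C^1$ norm at most $\delta$, keeps
$M+\mD\phi$ in $\mU$, and satisfies \eqref{step1} and \eqref{step2} on $Q$ with
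$2\delta'\abs{Q}$ in place of $\delta$. By Vitali's covering theorem, finitely many
disjoint squares of this kind cover $\Omega$ up to a set of measure less than
$\delta'$. Let $\phi$ be the sum of the corresponding functions. On the uncovered
set the field $M$ is unchanged and $E_p(M)$ is bounded. It remains to take
$\delta'$ small.
\end{proof}

\begin{proposition}\label{prop:fill}
Let $\Omega\subset\R^2$ be nonempty, bounded, and open. Let $X\in\mU$ and $\delta>0$.
There are a function $u$ on $\Omega$ and a function
$\phi\in W^{2,1}(\R^2)\cap C^1(\R^2)$, vanishing outside $\Omega$, such that
$\norm{\phi}_{C^1}\le\delta$ and
\begin{equation}\label{fill}
	\mD\phi=\bigl(P(u)-X\bigr)\mathbf 1_\Omega\quad\text{a.e.\ in }\R^2 .
\end{equation}
For each $p<p_*$, the norm $\norm{u}_{L^p(\Omega)}$ is bounded independently
of $\delta$.
\end{proposition}

\begin{proof}
Let $M_1=X$ and $\eps_n=(1-\theta_*)n^{-1/2}$. Given $M_n$, put
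$e_n(p)=\iint_\Omega E_p(M_n)\dxdt$. Apply Lemma \ref{lem:step} with $\eps=\eps_n$ and the
positive tolerance
\[
	\min\Bigl\{2^{-n}\delta,\ \eps_n^2\min_{3\le p\le4}e_n(p)\Bigr\}.
\]
This gives $\phi_n\in C_c^\infty(\Omega)$ and $M_{n+1}=M_n+\mD\phi_n$, with
\[
	e_{n+1}(p)\le\bigl(\varrho_p(\eps_n)+\eps_n^2\bigr)e_n(p),\qquad
	\norm{\partial_x^2\phi_n}_{L^p}^p\le3e_n(p).
\]
Fix $p\in[3,p_*)$. By Lemma \ref{lem:drop}, the factor in the first inequality is
at most $1-cn^{-1/2}+Cn^{-1}$, where $c=c(p)>0$. Hence
\[
	e_n(p)\lesssim e^{-c\sqrt n},
\]
with a constant independent of $\delta$. It follows that
$\sum_n\norm{\partial_x^2\phi_n}_{L^p}\lesssim1$, so $a(M_n)$ converges in
$L^p(\Omega)$ to a function $u$. By \eqref{distance}, $\sigma(M_n)\to0$ in $L^{p/2}$
and $\kappa(M_n)\to0$ in $L^{p/3}$. In view of \eqref{invert},
$M_n\to P(u)$ in $L^1(\Omega)$. Therefore $\phi=\sum_n\phi_n$ converges in
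$C^1(\R^2)$ and in $W^{2,1}(\R^2)$, and it satisfies \eqref{fill}.
\end{proof}

\begin{remark}\label{rem:many}
As $\delta\to0$, \eqref{fill} shows that $u\to a(X)$ and
$u^2\to a(X)^2+\sigma(X)$ in the sense of distributions on $\Omega$. Since
$\sigma(X)>0$, no single function $u$ can occur for arbitrarily small $\delta$.
Thus Proposition \ref{prop:fill} produces infinitely many different functions.
\end{remark}

We can now prove the first main result. Note that \eqref{burgers} and
\eqref{energy}, with inequality or equality, are invariant under translations and
under the changes $u\mapsto u(x-ct,t)+c$ and $u\mapsto ru(x,rt)$, $r>0$. We may
therefore normalize a downward jump to have left value $1$ and right value $-1$.

\begin{proof}[Proof of Theorem \ref{thm:nonunique}]
{\bf Part (iii).}
Apply Proposition \ref{prop:fill} with $\Omega=O$, $X=(0,1,0)$, and $\delta=1/n$,
and use Remark \ref{rem:many}.

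\medskip\noindent{\bf Part (ii).}
Let $u_\mp=\pm1$ and $c=1/\sqrt3$. Define
\[
	M=\begin{cases}
		P(1),&x<-ct,\\
		X:=(0,\,1+2c,\,0),&\abs{x}<ct,\\
		P(-1),&x>ct .
	\end{cases}
\]
We have $P(\mp1)-X=\mp(1,\pm2c,3c^2)$, so the jump conditions for \eqref{linear}
hold across $x=\pm ct$. Thus $M$ solves \eqref{linear} with $g_1=g_2=0$ and initial
value $P(u_0)$. Also $X\in\mU$. Apply Proposition \ref{prop:fill} in each of the sets
$\{\abs{x}<ct,\ j<t<j+1\}$, $j=0,1,\dots$, and add the resulting fields $\mD\phi$
to $M$. Each of them solves the homogeneous system on all of $\R^2$ and vanishes
for $t<0$. The sum is locally finite and has the form $P(u)$. So $u$ satisfies
\eqref{weak}, and it satisfies \eqref{weak-energy} with equality.
Remark \ref{rem:many} gives infinitely many such solutions.

\medskip\noindent{\bf Part (i).}
Normalize so that the shock is at the origin, with $\bar u(0\mp,0)=\pm1$ and
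$\bar v(0,0)=0$. The initial time is now negative. We construct a bounded field $M$
that satisfies \eqref{linear} with $g_1=0$ and $g_2\le0$, and that lies on the
curve except in a small region, where it is a constant in $\mU$.

Choose $r>0$ so that $\abs{\bar u(x,0)-1}\le0.01$ on $(-r,0)$ and
$\abs{\bar u(x,0)+1}\le0.01$ on $(0,r)$. Let $v^-(\cdot,0)$ equal $\bar v(\cdot,0)$ on
$[-r,0]$, continued with slope $1$. Let $v^+(\cdot,0)$ equal $\bar v(\cdot,0)$ on
$[0,r]$, continued with slope $-1$. Extend $v^\pm$ to $t>0$ by the Hopf--Lax formula.
This formula preserves bounds on slopes, so
\[
	\abs{v^\pm_x\pm1}\le0.01,\qquad-0.52\le v_t^\pm\le-0.49 .
\]
It also commutes with taking minima, and $\bar v(\cdot,0)=\min(v^-,v^+)(\cdot,0)$ on
$[-r,r]$. By finite speed of propagation, there is $t_1\in(0,r/4)$, as small as we
wish, such that $\bar v=\min(v^-,v^+)$ for $\abs{x}\le r/2$ and $0\le t\le t_1$.

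The equations $v^\pm(\gamma_\pm(t),t)=-t$ define Lipschitz curves with
$-t<\gamma_-(t)<0<\gamma_+(t)<t$ for $t>0$. Let
\[
	\Omega=\{(x,t):0<t<t_1,\ \gamma_-(t)<x<\gamma_+(t)\}.
\]
In the rectangle above, $\bar v=v^-$ to the left of $\Omega$ and $\bar v=v^+$ to the
right of $\Omega$. For $t<t_1$, define
\[
	M=(0,2,0)\ \text{ in }\Omega,\qquad M=P(\bar u)\ \text{ outside }\Omega .
\]
The function $v$ equal to $-t$ in $\Omega$ and to $\bar v$ elsewhere is Lipschitz,
and $m_1=v_x$, $m_2=-2v_t$. Hence $g_1=0$.

The field $M$ is locally of bounded variation. The measure $g_2$ vanishes in
$\Omega$ and is nonpositive outside $\overline\Omega$, so it remains to examine the
curves $\gamma_\pm$. The trace of $\bar u$ to the right of $\gamma_+$ is $-\rho$, with
$\abs{\rho-1}\le0.01$. The jump condition for the first equation gives
$\gamma_+'=(2-\rho^2)/(2\rho)$. Therefore the density of $g_2$ on $\gamma_+$, with
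respect to $dt$, is
\[
	-\frac{\rho^3}3-\gamma_+'\,\frac{\rho^2-2}2
	=\frac{3(2-\rho^2)^2-4\rho^4}{12\rho}<0 .
\]
The curve $\gamma_-$ is treated in the same way, using the symmetry
$(x,u)\mapsto(-x,-u)$.

For $t>t_1$, put $M=P(\tilde u)$, where $\tilde u$ is the entropy solution with the
bounded data $m_1(\cdot,t_1-)$ at time $t_1$. Across $t=t_1$, the component $m_1$ does
not jump. The component $m_2$ drops from $2$ to $0$ on
$(\gamma_-(t_1),\gamma_+(t_1))$ and does not jump elsewhere. Thus $g_1=0$ and
$g_2\le0$ for all times.

Finally, apply Proposition \ref{prop:fill} in $\Omega$ with $X=(0,2,0)$. Then
$M+\mD\phi=P(u)$ for a function $u$, and adding $\mD\phi$ does not change $g_1$ or
$g_2$. So $u$ is an admissible solution. It equals $\bar u$ before the time of
the chosen shock, it is bounded outside $\Omega$, and it belongs to $L^p(\Omega)$
for all $p<p_*$. By Remark \ref{rem:many}, there are infinitely many such
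solutions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFS}
K.~Astala, D.~Faraco, and L.~Sz\'ekelyhidi, Jr.
Convex integration and the $L^p$ theory of elliptic equations.
\emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 7:1--50, 2008.

\bibitem{Burkholder}
D.~L. Burkholder.
Boundary value problems and sharp inequalities for martingale transforms.
\emph{Ann. Probab.}, 12:647--702, 1984.

\bibitem{CC}
G.~Cao and G.-Q. Chen.
Minimal entropy conditions for scalar conservation laws with general convex fluxes.
\emph{Quart. Appl. Math.}, 81, 2023.

\bibitem{CDK}
E.~Chiodaroli, C.~De~Lellis, and O.~Kreml.
Global ill-posedness of the isentropic system of gas dynamics.
\emph{Comm. Pure Appl. Math.}, 68:1157--1190, 2015.

\bibitem{CT}
M.~Colombo and R.~Tione.
Non-classical solutions of the $p$-Laplace equation.
arXiv preprint, 2022.

\bibitem{Dafermos}
C.~M. Dafermos.
\emph{Hyperbolic Conservation Laws in Continuum Physics}.
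Springer, fourth edition, 2016.

\bibitem{DOW}
C.~De~Lellis, F.~Otto, and M.~Westdickenberg.
Minimal entropy conditions for Burgers equation.
\emph{Quart. Appl. Math.}, 62:687--700, 2004.

\bibitem{Faraco}
D.~Faraco.
Milton's conjecture on the regularity of solutions to isotropic equations.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 20:889--909, 2003.

\bibitem{GO}
L.~Giacomelli and F.~Otto.
New bounds for the Kuramoto--Sivashinsky equation.
\emph{Comm. Pure Appl. Math.}, 58:297--318, 2005.

\bibitem{GJO}
M.~Goldman, M.~Josien, and F.~Otto.
New bounds for the inhomogenous Burgers and the Kuramoto--Sivashinsky equations.
\emph{Comm. Partial Differential Equations}, 40:2237--2265, 2015.

\bibitem{GP}
F.~Golse and B.~Perthame.
Optimal regularizing effect for scalar conservation laws.
\emph{Rev. Mat. Iberoam.}, 29:1477--1504, 2013.

\bibitem{IS}
T.~Iwaniec and C.~Sbordone.
Weak minima of variational integrals.
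\emph{J. Reine Angew. Math.}, 454:143--161, 1994.

\bibitem{KT}
K.~H. Karlsen and J.~D. Towers.
Compactness estimates for difference schemes for conservation laws with
discontinuous flux.
arXiv preprint, 2023.

\bibitem{KMS}
B.~Kirchheim, S.~M\"uller, and V.~\v{S}ver\'ak.
Studying nonlinear pde by geometry in matrix space.
In \emph{Geometric Analysis and Nonlinear Partial Differential Equations},
pages 347--395. Springer, 2003.

\bibitem{KV}
S.~G. Krupa and A.~F. Vasseur.
On uniqueness of solutions to conservation laws verifying a single entropy condition.
\emph{J. Hyperbolic Differ. Equ.}, 16:157--191, 2019.

\bibitem{Kruzkov}
S.~N. Kru\v{z}kov.
First order quasilinear equations in several independent variables.
\emph{Mat. Sb.}, 81(123):228--255, 1970.

\bibitem{LO}
X.~Lamy and F.~Otto.
On the regularity of weak solutions to Burgers' equation with finite entropy
production.
\emph{Calc. Var. Partial Differential Equations}, 57, 2018.

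\bibitem{MS}
S.~M\"uller and V.~\v{S}ver\'ak.
Convex integration for Lipschitz mappings and counterexamples to regularity.
\emph{Ann. of Math. (2)}, 157:715--742, 2003.

\bibitem{Panov}
E.~Yu. Panov.
Uniqueness of the solution of the Cauchy problem for a first order quasilinear
equation with one admissible strictly convex entropy.
\emph{Math. Notes}, 55:517--525, 1994.

\bibitem{PV}
S.~Petermichl and A.~Volberg.
Heating of the Ahlfors--Beurling operator: weakly quasiregular maps on the plane
are quasiregular.
\emph{Duke Math. J.}, 112:281--305, 2002.

\bibitem{Sz}
L.~Sz\'ekelyhidi, Jr.
Weak solutions to the incompressible Euler equations with vortex sheet initial data.
\emph{C. R. Math. Acad. Sci. Paris}, 349:1063--1066, 2011.

\bibitem{Tartar}
L.~Tartar.
Compensated compactness and applications to partial differential equations.
In \emph{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium, Vol. IV},
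pages 136--212. Pitman, 1979.

\end{thebibliography}

\end{document}
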